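# Curve shortening with surgeries and Joyce's conjecture in dimension one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Joyce's conjecture on Lagrangian mean curvature flow with surgeries for compact Calabi–Yau manifolds of complex dimension one. A graded immersed curve on a flat torus, equipped with a bounding cochain in family Floer form, has a unique curve shortening flow with surgeries that preserves its object in the Fukaya category. The flow exists for all time and has at most as many surgeries as the initial curve has double points. It converges to closed geodesics representing the Harder–Narasimhan factors of the object. Nothing is assumed about the singularities. Uniqueness follows from a comparison principle: the flow does not increase the interleaving distance.

## 1. Introduction

Mean curvature flow is the natural way to look for special Lagrangians in a Calabi–Yau manifold, but it develops singularities. Refining a proposal of Thomas–Yau [TY], Joyce [J] conjectured that Floer theory dictates how to pass them. A graded immersed Lagrangian with a bounding cochain in the sense of Akaho–Joyce [AJ] should have a unique flow with surgeries, defined for all time. Its class in the derived Fukaya category should not change. The limit should be a union of special Lagrangians, one for each Harder–Narasimhan factor of that class.

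Palmer–Woodward [PW1] showed that Floer cohomology is constant while the flow is smooth and the bounding cochain has positive valuation. In [PW2] they showed, in dimension at least two, that it survives the opening of a neck at a transverse double point where the valuation has reached zero. They point out in [PW1] that the conjecture is open even for curves on surfaces. Valuations may reach zero at several points at once, at tangencies, or just as the curvature blows up, and the tangles that can vanish into a singular point are not classified [A+]. In this paper we prove the conjecture in complex dimension one.

Let $X$ be a flat torus, fibred over the circle by parallel closed geodesics $F_x$. We record a local system and a bounding cochain on a graded curve $L$ by the family of Floer complexes $CF(F_x,L)$, and call the result a *brane* (Definition 2.2). A brane determines an object $E$ in the derived category of the mirror Tate curve. By homological mirror symmetry [PZ, AS] this is the derived Fukaya category of $X$. Areas filter the morphisms between branes, so two branes representing $E$ have an *interleaving distance* $d$.

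When $L$ moves by curve shortening, the valuations in a brane change in a prescribed way. Following [PW1] we call this the *Euler flow*. A *flow with surgeries* is a $d$-continuous path of representatives of $E$ that is locally an Euler flow outside a finite set of times (Definition 2.4). The definition does not prescribe the surgeries.

**Theorem 1.1** (Existence). *Let $M_0$ be a brane on a smooth compact graded curve $L_0$ with $n$ double points. Assume that the fibres are longer than $L_0$ and have only non-degenerate tangencies with it. Then $M_0$ extends to a flow with surgeries $M_t$, $t\in[0,\infty)$. The curves $L_t$ form a smooth curve shortening flow except at no more than $n$ times. At such a time they converge in the Hausdorff metric to a piecewise smooth curve together with finitely many points. The flow continues from this curve, with its branches reconnected at finitely many points, and the number of double points drops.*

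The assumption on the fibres only concerns the choice of fibration. For a given $L_0$ it holds for a dense set of rational directions, by Sard's theorem.

**Theorem 1.2** (Contraction and uniqueness). *If $M_t$ and $N_t$ are flows with surgeries representing the same object, then $d(M_t,N_t)$ is non-increasing. Two flows with the same initial brane stay at distance zero, and have the same graded curves outside finitely many times.*

**Theorem 1.3** (Convergence). *In Theorem 1.1, each component that remains after the last surgery converges smoothly to a closed geodesic, possibly multiply covered. The phases $\varphi$ of these geodesics are exactly those of the Harder–Narasimhan factors $E^\varphi$ of $E$. For large $t$, the components tending to phase $\varphi$ carry a brane representing $E^\varphi$.*

**Corollary 1.4.** *The object $E$ is zero if and only if the curve disappears in finite time. A non-zero $E$ is semistable if and only if the flow converges to a special Lagrangian.*

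**Example 1.5.** On the square torus take the circles $y=0$ and $y=x$, with bounding cochain $q^v$ at their crossing. The circles do not move, but the valuation at time $t$ is $v-\pi t/4$. At $t=4v/\pi$ a neck opens. The resulting embedded circle converges to a geodesic of slope $1/2$. It represents a stable bundle of rank two, a non-split extension of the two line bundles we started with.

The proof does not classify singularities. At a singular time we take the limit of the brane, and a normal form for the limit tells us how to reconnect the branches. A count of endomorphisms shows that the number of double points then drops.

Surgeries of this flow were previously constructed for circle-invariant surfaces by Lotay–Oliveira [LO], and at neck pinches of surfaces by Lotay–Schulze–Székelyhidi [LSS]. Kapota–Solomon [KS] study a different evolution, by special Lagrangian webs, and show that it terminates on the two-torus, also by counting crossings.

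The view of a brane as a non-archimedean metric on a fixed object is due to Haiden–Katzarkov–Kontsevich–Pandit [HKKP2]. Our comparison principle is a relative of their monotonicity [HKKP1] and of the uniqueness argument in [TY]. The normal form combines those of Barannikov [B] and Bruhat, in the spirit of [HKK]. The limit is an explicit analogue of the completeness theorem for sheaves in [AI]. We rely on the local backward uniqueness theorem of Angenent–Sesum–Sun [ASS].

Two conventions should be noted. We take the family Floer description as the definition of a brane. Its translation into polygon counts is recalled in Remark 2.5, but is neither reproved nor used. We also work over the field of Hahn series, which contains the Novikov field, because one limit requires spherical completeness.

## 2. Branes and their Euler flow

After rescaling, $X=\mathbb R^2/\mathbb Z^2$ with area form $dx\wedge dy$ and holomorphic form $\Omega=(dx+\tau\,dy)/\sqrt{\operatorname{Im}\tau}$, where $\operatorname{Im}\tau>0$. The fibres are the circles on which $x$ is constant. Put $\psi=\arg\tau$ and $\vartheta(p)=\arg(1+\tau p)$. The function $\vartheta$ increases from $\psi-\pi$ to $\psi$.

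A *curve* is a compact immersed one-manifold $L$, possibly disconnected or empty. It carries a grading $\theta:L\to\mathbb R$, a continuous argument of $\Omega$ on the unit tangent vector. Let $n(L)$ be the number of *double points*, that is, unordered pairs of points with the same image. It is always assumed finite. A *fold* is a critical point of $x$ on $L$, and $L$ is *tame* if its folds are non-degenerate.

Away from the folds, $L$ consists of graphs $y=y_i(x)$, called *strands*. On a strand $\theta_i=\vartheta(y_i')-m\pi$, and the integer $m$ is its *degree*. At a non-degenerate fold the following holds.

> (F) The two strands have degrees $m$ and $m+1$. The one of degree $m$ is the upper strand if $x$ has a maximum, and the lower strand if $x$ has a minimum.

Under curve shortening $\partial_ty_i=\partial_x\theta_i$. The folds *retreat*: local maxima of $x$ decrease and local minima increase.

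We also need the curves that occur at singular times. A *cornered curve* is given by a finite set $S\subset\mathbb R/\mathbb Z$ and, over each complementary interval, finitely many smooth strands with assigned degrees. These have finite length and are pairwise disjoint in $X$. Their ends over $S$ are grouped into pairs, and paired ends lie at the same point. A pair coming from opposite sides has equal degrees. A pair coming from the same side is called a fold and satisfies (F).

Let $\Lambda=\mathbb C((q^{\mathbb R}))$ be the field of Hahn series and $\Lambda_0$ its valuation ring. For a compact interval $I$, possibly a point, let
$$R_I=\Big\{\sum_{k\in\mathbb Z}a_kz^k\ :\ a_k\in\Lambda,\ \ \operatorname{val}a_k+kx\to\infty\text{ as }|k|\to\infty,\text{ for all }x\in I\Big\}.$$
This is the ring of functions on the annulus $\operatorname{val}z\in I$ in the Tate curve $\mathbb G_m/q^{\mathbb Z}$. Intervals in $\mathbb R/\mathbb Z$ are lifted to $\mathbb R$, and shifting the lift by one multiplies $z$ by $q$.

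A semistable bundle of slope $\mu$ has *phase* $\vartheta(\mu)$, a torsion sheaf has phase $\psi$, and the shift $[1]$ adds $\pi$. This is the stability condition with central charge $\int\Omega$. Every object is the direct sum of its Harder–Narasimhan factors.

**Definition 2.1** (Weighted complexes). A *weighted complex* $M$ consists of:

(a) a finite set of *cuts* dividing $\mathbb R/\mathbb Z$ into closed intervals, the *charts*;

(b) for each chart $I$, a complex $(M_I,D)$ of free $R_I$-modules with a finite homogeneous basis, and a continuous function $f_i$ on $I$ for each generator $i$;

(c) for each cut $c$, a homotopy equivalence $g_c$ over $R_c$ from the complex on its left to the complex on its right, the *transition*.

These data glue to an object $E(M)$ in the derived category of the Tate curve.

A matrix between such modules is a sum of *terms* $az^k$, each taking a generator $i$ to a generator $j$. The triple $(i,j,k)$ is the *type* of the term, and its *weight* is the function
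$$w(x)=\operatorname{val}a+kx+f_j(x)-f_i(x).$$
The weight of a matrix is the minimum of the weights of its terms. It is continuous in $x$, and the weight of a product is at least the sum of the weights. A matrix is *positive* if its weight is.

A cochain in $\operatorname{Hom}(M,N)$ is defined after adding finitely many cuts with identity transitions. It consists of matrices $\alpha_I$ on the charts and matrices $h_c$, of degree one less, at the cuts. In degree zero it is closed if the $\alpha_I$ are chain maps and
$$g_c\alpha_--\alpha_+g_c=Dh_c+h_cD,\tag{2.1}$$
where $\alpha_\pm$ are the components on the two sides of $c$. Composition is $(\alpha,h)(\alpha',h')=(\alpha\alpha',h\alpha'_-+\alpha_+h')$. This is a Čech complex for a cover by annuli, so it computes $\operatorname{RHom}(E(M),E(N))$.

Fix an object $E$, and consider weighted complexes with a given isomorphism $E(M)\cong E$. An *$\epsilon$-isomorphism* is a pair of closed cochains $\alpha:M\to N$ and $\beta:N\to M$ with three properties. They represent the identity of $E$. They have weight at least $-\epsilon$. Finally, $\beta\alpha-1$ and $\alpha\beta-1$ are boundaries of cochains of weight at least $-2\epsilon$. The infimum of such $\epsilon$ is the pseudometric $d(M,N)$.

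**Definition 2.2** (Branes). Let $L$ be tame or cornered. A *brane on $L$* is a weighted complex with the following properties.

(a) Over each chart, $L$ is a union of graphs over the whole chart and of *caps*, which are arcs with one fold and both ends on the same side. Each strand gives a generator of its degree, with $f_i'=y_i$ for some lift $y_i$ to $\mathbb R$.

(b) The two generators of a cap span a direct summand. Its differential is a single term, whose weight at $x$ is the area of the part of the cap beyond $x$. From the fold onwards the two generators are called *dead*, and their functions $f_i$ are continued in any way that keeps this weight zero. All other generators are *live*. The differential on the summand spanned by the graphs is positive.

(c) The transition $g_c$ is supported on the live generators, where it has the form $\Delta(1+P_c)$ with $P_c$ positive. The matrix $\Delta$ matches generators belonging to the same point of $L$, by terms with $w(c)=w'(c)=0$.

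The slope $w'=k+y_j-y_i$ of a term is the vertical distance between lifts of its two strands. Adding a cut, dropping a dead pair, or changing its continuation gives a $0$-isomorphic complex.

Suppose that $L$ moves by curve shortening. The *Euler flow* of a brane keeps all matrices fixed and sets
$$\partial_tf_i=\theta_i.$$
For a dead generator, $\theta_i$ means the value of $\theta$ at its fold.

**Lemma 2.3.** *Let $M$ be a brane on $L_0$. Let $L_t$ be the flow of $L_0$ if $L_0$ is tame, and the flow of Lemma 4.2 if it is cornered. For small $t$ the Euler flow $M_t$ is a brane on $L_t$, and $d(M,M_t)\le t\sup|\theta|$.*

*Proof.* The relation $f_i'=y_i$ persists because $\partial_ty_i=\partial_x\theta_i$. The area of a cap beyond $x$ changes at the rate $\theta_j-\theta_i$, as does the weight of its differential. The terms of $\Delta$ keep weight zero. The other conditions are strict inequalities. The identity matrix gives the bound on $d$. ∎

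**Definition 2.4** (Flows with surgeries). A *flow with surgeries* is a $d$-continuous family $M_t$ of weighted complexes representing $E$, with the following property for all $t$ outside a finite set of *exceptional times*. The complex $M_t$ is a brane on a tame curve, and for small $h\ge0$ the complex $M_{t+h}$ is at distance zero from the Euler flow of $M_t$ for time $h$.

**Remark 2.5.** Let $L$ be generic, with a rank one local system and a bounding cochain $b$ as in [AJ]. The differential of $CF(F_x,(L,b))$ counts polygons with one side on $F_x$ and further corners labelled by $b$. The variable $z$ records the holonomy along that side. The weight of a term is the area of the polygon plus the valuations of its labels. When $x$ passes a fold, two generators cancel. When $x$ passes a double point $p$, the complex changes at most by a handle slide with coefficient $b_p$; this uses the Maurer–Cartan equation. The outcome is the data of Definition 2.2, with $\Delta$ the local system. This is the family Floer complex [F]. It is the Novikov version of a Morse complex sequence, which for Legendrian knots is equivalent to an augmentation [HR]. See [IK] for the corresponding relation between bounding cochains and sheaves.

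## 3. The comparison principle

**Proposition 3.1.** *Let $M_t,N_t$, $0\le t\le t_0$, be Euler flows of branes on tame curves that remain branes. Let $\alpha\in\operatorname{Hom}(M,N)$ have negative degree, or be closed of degree zero. If $\alpha$ has weight at least $a$ at time zero, then it has weight at least $a$ at all these times.*

*Proof.* For a generator of degree $m$, the speed $\partial_tf$ lies in $[\psi-(m+1)\pi,\psi-m\pi]$. For a live generator it lies in the interior. For a dead generator it is the lower endpoint if the generator is the source of its cap's differential, and the upper endpoint if it is the target. Hence the weight of a term of negative degree never decreases. This settles the first case, and also the components $h_c$ in the second.

Let $\alpha$ be closed of degree zero, and fix $\eta>0$. Suppose there is a first time $t$ at which a term of some $\alpha_I$ has weight $a_*=a-\eta-\eta t$ at some point $x$. Say that this term takes $i$ to $j$. At $(x,t)$ we have
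$$\theta_j-\theta_i=\partial_tw\le-\eta.\tag{3.1}$$

*Both generators are live.* If $x$ is a cut, the right side of (2.1) has weight greater than $a_*$. By Definition 2.2(c), the term then continues across $x$ with the same weight and slope. So in all cases $w$ has a two-sided minimum at $x$. Thus $y_j'\ge y_i'$. The degrees are equal, so $\theta_j\ge\theta_i$, contradicting (3.1).

*The generator $j$ is dead.* By (3.1) it is the source of its cap. Let $j'$ be the target. The entry of $D\alpha_I$ from $i$ to $j'$ has weight $a_*$ at $x$, and so does that of $\alpha_ID$. Therefore $Di$ has weight zero at $x$, which makes $i$ a dead source too. Then $\theta_i=\theta_j$, contradicting (3.1).

*Only $i$ is dead.* By (3.1) it is the target of its cap. Let $i'$ be the source. The entry of $\alpha_ID$ from $i'$ to $j$ has weight $a_*$. That of $D\alpha_I$ has larger weight, because $j$ is live. This is again a contradiction.

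Letting $\eta\to0$ proves the claim. ∎

**Lemma 3.2.** *Branes on tame curves at distance zero have the same graded curve.*

*Proof.* Otherwise, after exchanging $M$ and $N$ if necessary, there is an interval $J$ without cuts or folds over which some strand $i$ of $M$ misses all strands of $N$ of its degree. Drop the dead pairs. There is $\hbar>0$ such that both differentials have weight at least $\hbar$ on $J$.

Let $(\alpha,\beta)$ be an $\epsilon$-isomorphism. By (2.1), the components of $\alpha$ agree across its cuts in $J$ up to weight $\hbar-\epsilon$. The terms of $\alpha$ starting at $i$ have slopes bounded away from zero. Following each of them in the direction of decreasing weight, we see that at the midpoint of $J$ it has weight at least $\eta-\epsilon$, with $\eta>0$ independent of $\epsilon$. So the $(i,i)$ entry of $\beta\alpha$ has weight at least $\eta-2\epsilon$ there. But $\beta\alpha-1$ has weight at least $\hbar-2\epsilon$. This is impossible for small $\epsilon$. ∎

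*Proof of Theorem 1.2.* By Proposition 3.1, an $\epsilon$-isomorphism remains one under the Euler flows. So the continuous function $d(M_t,N_t)$ is locally non-increasing to the right of every time outside a finite set. It is therefore non-increasing. The last assertion follows from Lemma 3.2. ∎

The same reasoning with Lemma 2.3 shows that a flow with surgeries satisfies $d(M_s,M_t)\le|s-t|\sup|\theta|$.

## 4. Limits and restarts of curves

We use the following facts about curve shortening on a flat torus.

**(S)** *Sturm's theorem* [An1, An2]. Three counts do not increase along the flow: double points, intersections with a fixed closed geodesic, and tangents in a fixed direction. (Components that are geodesics in that direction are ignored.) At positive times each count is finite, and the points counted are non-degenerate except when the count drops. An isolated zero of the relevant function at the initial time leaves at most one zero behind, and none if it is not a sign change.

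**(A)** *Avoidance and interior estimates.* The curve $L_{t+h}$ lies within distance $\sqrt{2h}$ of $L_t$. Bounded graphical solutions satisfy interior estimates of all orders [EH].

**(B)** *Backward uniqueness* [ASS, Theorem 3.1 and Proposition 2.6]. Let two graphical solutions over an interval be smooth up to time $T$. If for $t<T$ their intersections are transverse and bounded in number, then they do not coincide on any subinterval at time $T$.

In the situation of (B), the graphs meet in only finitely many points at time $T$. Indeed, surround such a point by a small interval at whose ends the graphs differ. By the maximum principle it contains an intersection at all slightly earlier times.

**(E)** *Embedded arcs are not singular.* Suppose that for $t<T$ the curvature is bounded outside finitely many arcs, each embedded in a disc. Suppose that on each arc the ratio of chord to arc length is bounded below for pairs containing an endpoint. Then the curvature is bounded.

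Indeed, the ratio is then bounded below for all pairs by [Hu, Theorem 2.1]. This excludes the possible blow-ups, which are closed shrinkers and the Grim Reaper [Al, Hu].

**Lemma 4.1** (Limit curves). *Let $L_t$, $t<T$, be a smooth flow of tame curves, and let $Y$ be its Hausdorff limit as $t\to T$. There is a finite set $S\subset\mathbb R/\mathbb Z$ over which $Y$ is finite. Over its complement, $L_t$ converges smoothly to finitely many pairwise disjoint graphs, which extend continuously to $S$.*

*Proof.* The Hausdorff limit exists by (A). Near $T$ the number of folds is constant, and their $x$-coordinates are monotone, so they converge. Away from these limits, $L_t$ consists of graphs that converge smoothly by (A). By (S) and (B), the limit graphs meet in finitely many points. Let $S$ consist of the limits of the folds and the $x$-coordinates of these points, with further points added so that $|S|\ge3$.

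Now exchange the roles of $x$ and $y$. Away from finitely many heights, $L_t$ consists of smoothly converging graphs over the $y$-axis. By (S) and (B), each limit graph meets a given fibre in finitely many points. So $Y$ is finite over $S$. The set of limit points of a strand at an end is connected and finite, hence a single point. ∎

At a point of a cornered curve $\Gamma$ over $S$, the ends of the strands are cyclically ordered, and the pairing groups them into arcs. Let $\nu(\Gamma)$ be the total number of pairs of arcs whose ends interleave.

**Lemma 4.2** (Restart). *Let $\Gamma$ be a cornered curve. There is a smooth flow of tame curves $L_t$, $0<t<h$, no longer than $\Gamma$, with $n(L_t)=\nu(\Gamma)$. As $t\to0$, they converge to $\Gamma$ in the Hausdorff metric and smoothly on the strands. One fold of $L_t$ retreats from each fold of $\Gamma$, and there are no others. If $\Gamma$ is a smooth immersed curve, $L_t$ can be taken to be its usual flow.*

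*Proof.* In a tiny box around each point over $S$, replace $\Gamma$ by embedded graphs and caps according to the pairing. Draw each cap on its own side of the point, and let two arcs cross once if they interleave and not otherwise. By (F), this gives graded tame curves $\Gamma^k\to\Gamma$ with converging lengths.

A thin neighbourhood of $\Gamma$ consists of small boxes joined by disjoint tubes around the strands. By (A), the flows of the $\Gamma^k$ stay in it for a time $h$ independent of $k$. Each component follows a closed path of tubes without backtracking, and its homotopy class cannot change. So it needs at least one fold for each fold of $\Gamma$. By (S) it has no others, and hence each tube contains exactly one graph. Interleaved arcs must cross, and by (S) there are no other double points. The arcs in the boxes thus stay embedded, and by (E) the flows are smooth up to time $h$.

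The integral of the squared curvature over space and time is bounded by the length. For any small $s>0$, each flow therefore has a time in $[s/2,s]$ at which this spatial integral is $O(1/s)$. By the estimates for curves with square-integrable curvature [An2], a subsequence converges smoothly on a short time interval inside $(s/2,2s)$. The limit flow lies in the same neighbourhood and has no more folds or double points than the approximations. By the preceding paragraph it is smooth up to time $h$, and the subsequence converges to it there by continuous dependence.

Let $s\to0$ and take a diagonal sequence. Using thinner neighbourhoods for shorter times gives the convergence to $\Gamma$. If $\Gamma$ is smooth, the last sentence of (S) lets us apply the counting argument directly to its flow. ∎

## 5. The limit of a brane at a singular time

In this section and the next, $M_t$, $t<T$, is a flow with surgeries whose curves form a smooth tame flow near $T$. We use the notation of Lemma 4.1.

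**Lemma 5.1** (Moving terms). *Suppose that over an interval $J$ all charts have the same generators, with continuous functions $f_i$, and that the transitions inside $J$ are $1+P_c$ with $P_c$ positive. Fix a set of types whose weights are monotone on $J$. Then changes of basis of the form $1+\text{positive}$ remove all terms of these types from the $P_c$.*

*Proof.* Let $\hbar$ be the least weight of any $P_c$. Let $u$ be the sum of the unwanted terms of $P_c$ with non-decreasing weight. It converges and is positive on the charts of $J$ to the right of $c$. Changing basis by $1+u$ on all these charts cancels $u$ in $P_c$. Its other effects on the transitions inside $J$ have weight exceeding that of $u$ by at least $\hbar$. Treat decreasing terms in the same way on the left, and do this for every $c$. Each round raises the weight of the unwanted terms by $\hbar$, so the process converges. ∎

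There is a linear version. Suppose a term in the component $h_c$ of a cochain has monotone weight. Extend it along the charts in the direction of increasing weight, and subtract the boundary of the result. This *moves* the term to an end of $J$ without lowering its weight.

**Proposition 5.2** (Limit branes). *There are a cornered curve $\Gamma$, whose strands are the limit graphs of Lemma 4.1, and a brane $M_T$ on $\Gamma$, such that $d(M_t,M_T)\to0$ as $t\to T$.*

We first set up a way to control terms between distant strands. For $\xi\in S$, call $y\in\mathbb R$ a *height* if $(\xi,y)\in Y$. Let $\rho\in(0,1]$ bound from below the distance between distinct heights over the same $\xi$. Choose $\delta_0>0$ so small that the *windows* $[\xi-\delta_0,\xi+\delta_0]$ are disjoint and miss the midpoints between points of $S$. We also require that over each window, for $t$ near $T$, every $y_i$ stays within $\rho/8$ of a height $\bar y_i$. Continue dead generators so that $f_i'$ does the same.

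The *jump* of a term of type $(i,j,k)$ over a window is $\sigma=k+\bar y_j-\bar y_i$. The term is *local* if $\sigma=0$ and *far* otherwise. The slope of a far term has the sign of $\sigma$ and size at least $3|\sigma|/4$. For $0<\kappa\le1$, define the *tilted weight*
$$w_\kappa(x)=w(x)-\tfrac12\kappa\,|\sigma|\,(\delta_0-|x-\xi|)$$
in the windows, and $w_\kappa=w$ elsewhere. Tilted weights are superadditive under products. For a far term, $w_\kappa$ is strictly monotone on the window, in the same direction as $w$. Call a matrix or cochain *$(\kappa,\epsilon)$-bounded* if all its terms satisfy $w_\kappa\ge-\epsilon$. The letter $C$ denotes constants independent of $t$.

*Proof of Proposition 5.2.*

**Step 1: Separating the far terms.** Continue each dead pair to the end of its window as a direct summand. The generators are then the same throughout the window, and after rescaling them the transitions are $1+\text{positive}$. Use Lemma 5.1 to remove the far terms from the transitions inside the windows. The result $\widetilde M_t$ is $0$-isomorphic to $M_t$.

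The new transitions preserve the weight of the part of $D$ with any given jump $\sigma$. For $\sigma\neq0$ this weight is thus continuous and positive on the window, with slope of constant sign and size at least $3|\sigma|/4$. Hence the far terms of $D$ have $w_1>0$.

Let $\alpha$ be either map in an $\epsilon$-isomorphism between $\widetilde M_s$ and $\widetilde M_t$. Move the far terms of its components $h_c$ to the ends of the windows, carrying them along by the transitions. By (2.1), the chart components then agree across each cut in a window up to a $(1,\epsilon)$-bounded error. Suppose the part of $\alpha$ of jump $\sigma\ne0$ had $w_1<-\epsilon$ somewhere. We could follow it in the direction of decreasing $w_1$ to an end of the window, where $w_1=w\ge-\epsilon$. This is a contradiction, so $\alpha$ is $(1,\epsilon)$-bounded.

**Step 2: Removing cuts.** Choose $\delta=\delta(t)\to0$ so that, outside the intervals $U_\xi=[\xi-\delta,\xi+\delta]$, the curve $L_t$ consists of disjoint graphs within $\delta$ of their limits. Outside the $U_\xi$, the differential is the sum of the differentials of the dead pairs and a matrix with $w_1>0$. Split off the dead pairs there by Gaussian elimination, and drop them.

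Between consecutive $U_\xi$, every term now has monotone tilted weight. Lemma 5.1, applied with $w_1$ in place of $w$, removes all cuts there. The result $M'_t$ is $0$-isomorphic to $\widetilde M_t$ by $(1,0)$-bounded maps.

**Step 3: Collapsing the intervals $U_\xi$.** The local transitions identify all the complexes over $U_\xi$ with a single complex $V$. Their composites have weight at least $-C\delta$. At each end of $U_\xi$, the complex $V$ splits into the complex of the adjacent chart and dead pairs.

A term with $w_1\ge0$ at one point of $U_\xi$ is $(\frac12,C\delta)$-bounded on all of $U_\xi$, since its slope is at most $|\sigma|+1$ in size. In particular the two splittings converge on $U_\xi$. Extend them to $\xi$ from the two sides and drop the dead pairs. Replace each $f_i$ by a fixed primitive of the corresponding limit graph, rescaling the generator to absorb the constant.

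We obtain a weighted complex $Q_t$ with cuts only at $S$ and one generator for each limit graph. Its differentials and transitions are $(\frac12,C\delta)$-bounded. So are homotopy inverses of the transitions and the associated homotopies. It is $C\delta$-isomorphic to $M'_t$ by $(\frac12,C\delta)$-bounded maps.

**Step 4: The limit.** On a chart $I$ of $Q_t$ the strands are disjoint except at the ends. So every term has strictly monotone tilted weight, except for the constant diagonal terms. There is $\eta_0>0$ such that each non-constant $w_\kappa$ changes by at least $\eta_0$ between the midpoint and either end. We need the following observation.

> $(*)$ Let $u$ be $(\kappa,\epsilon)$-bounded on $I$, with weight at least $\eta_0/2$ at the midpoint, and let $\epsilon$ be small. Let $r$ be the rank. Then $w_{\kappa/2}(u^r)$ is at least a positive constant independent of $u$ and $\epsilon$. Hence $(1+u)^{-1}$ exists and is $(\kappa/2,r\epsilon)$-bounded.

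By monotonicity it suffices to check this at the ends, say the left one. There the far terms and the non-increasing terms have $w_{\kappa/2}$ bounded below by a positive constant. The remaining terms are local and raise the position of a strand, so any product of $r$ of them vanishes. This proves $(*)$.

Choose $t_n\to T$ quickly and write $Q_n=Q_{t_n}$. By Steps 1–3 there are $\epsilon_n$-isomorphisms $\beta_n:Q_{n+1}\to Q_n$ that are $(\frac12,\epsilon_n)$-bounded, with $\sum\epsilon_n$ as small as we like. By moving their components $h_c$, we may assume that they and their homotopy inverses have cuts only at $S$.

At the midpoint of a chart, all non-constant terms of $D$, of $\beta_n$ and of its homotopy inverse have weight at least $\eta_0-C\epsilon_n$. So on each chart $\beta_n=\Delta_n(1+u_n)$. Here $u_n$ is as in $(*)$, and $\Delta_n$ is a constant diagonal matrix whose entries have valuation $O(\epsilon_n)$. Put $\epsilon'_n=C\sum_{m\ge n}\epsilon_m$. Rescaling the generators of $Q_n$ by constants of valuation $O(\epsilon_n')$, we can arrange $\Delta_n=1$ for all $n$.

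All the $\beta_n$ lie in one algebra of pairs $(\alpha_I,h_\xi)$. Put $G_n=\beta_1\cdots\beta_{n-1}$. By $(*)$, its inverse is $(\frac14,C\epsilon'_1)$-bounded. Let $\mathcal U_n$ be the $\Lambda_0$-module of $(\frac14,\epsilon_n')$-bounded pairs whose chart components have weight at least $\eta_0/2$ at the midpoints. The coset
$$\mathcal B_n=G_n(1+\mathcal U_n)$$
contains $G_m$ for all $m\ge n$.

The $G_m$ are $(\frac12,\epsilon'_1)$-bounded. So there is $k_0$, independent of $m$, such that their terms with $|k|>k_0$ have $w_{1/4}\ge\eta_0$. Discarding these terms keeps $G_m$ in $\mathcal B_n$, and puts it in a fixed finitely generated $\Lambda_0$-module. The field $\Lambda$ is spherically complete, so this module is linearly compact: cosets with the finite intersection property have a common point. Let $G\in\bigcap_n\mathcal B_n$.

Define $Q$ by transporting the differentials and transitions of $Q_1$ along $G$. Then $G_n^{-1}G:Q\to Q_n$ is an isomorphism. By $(*)$, it and its inverse are $(\frac18,C\epsilon_n')$-bounded. Letting $n\to\infty$ gives three conclusions:

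- The differentials and transitions of $Q$ are $(\frac18,0)$-bounded.
- For every $\epsilon>0$, each transition has a homotopy inverse and homotopies of weight at least $-\epsilon$.
- $d(M_t,Q)\to0$ as $t\to T$.

**Step 5: The normal form.** Fix $\xi\in S$. Far terms of $Q$ are positive at $\xi$. Modulo positive terms, the two differentials and the transition $\Phi$ at $\xi$ thus become complex matrices, with one block for each point of $Y$ over $\xi$.

A local term of weight zero at $\xi$ is non-negative on the left chart exactly when it is diagonal or goes from a strand to a lower one. On the right chart it must be diagonal or go to a higher one. Hence both reduced differentials are strictly triangular, and triangular changes of basis of the same kind are allowed. Such changes are diagonal plus positive away from $\xi$.

By Barannikov's normal form [B], triangular changes of basis turn each reduced differential into a partial matching of the strands. The matched pairs satisfy (F). Gaussian elimination splits them off as direct summands whose differentials are single terms. This uses a change of basis that is $1+\text{positive}$ at $\xi$, and so also nearby. We make all these changes on two short new charts $[\xi-\delta',\xi]$ and $[\xi,\xi+\delta']$. The matched pairs are then caps with folds at $\xi$.

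The caps are contractible at $\xi$, so we may replace $\Phi$ by its component between the unmatched summands. The differentials on these summands are positive. So, for every small $\epsilon$, the composites of $\Phi$ with its homotopy inverse of weight at least $-\epsilon$ are $1+\text{positive}$. Hence $\Phi$ is invertible and $\Phi^{-1}$ has weight at least zero.

Apply the Bruhat decomposition to the reduction of $\Phi$, in each block and each degree. After further allowed triangular changes, $\Phi=\Delta(1+\text{positive})$, where $\Delta$ matches the remaining left strands with the remaining right strands. Together with the caps, this pairs all the ends and defines $\Gamma$.

The transitions at $\xi\pm\delta'$ have the form required in Definition 2.2(c). On the long charts the differential is positive, since its terms are non-negative and strictly monotone up to $S$. We have constructed a brane $M_T$ on $\Gamma$ that is $0$-isomorphic to $Q$. ∎

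## 6. Surgery decreases the number of double points

**Proposition 6.1.** *For $t$ near $T$ we have $\nu(\Gamma)\le n(L_t)$. If equality holds, then $\Gamma$ is a smooth immersed curve and $L_t$ converges to it smoothly.*

*Proof.* Fix $\xi\in S$ and put $W=[\xi-\delta_0/2,\xi+\delta_0/2]$. Over $W$, the curve $L_t$ consists of $a$ arcs and $\ell$ closed components, with $n$ double points. The curve $\Gamma$ consists of $a$ arcs with corresponding ends, and has $\nu$ interleaved pairs. Gluing the two systems of arcs along their ends gives $\mu\le a$ loops, with $\mu=a$ exactly when the two pairings agree. We will show that
$$\nu\le n-(a-\mu).\tag{6.1}$$

This implies the proposition, by summing over $\xi$. If equality holds, then the pairings agree and all double points are accounted for by interleaved arcs. So the arcs are embedded. There are no closed components, since a closed graded plane curve has a double point. By (E) the curvature is bounded, and the smooth limit is $\Gamma$.

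Take $t=t_k$ with $k$ large. We may assume that the $M_{t_k}$ were perturbed slightly, keeping their matrices, so that the double points are transverse and none is a fold. Continue the dead generators generically.

**Step 1: Local endomorphisms.** Section 5 gives an $\epsilon$-isomorphism between $M'_t$ and $M_T$, with $\epsilon\to0$ as $k\to\infty$. There is $\hbar>0$, independent of $k$, such that all far terms of these two complexes and of the two maps have weight greater than $3\hbar$ over $W$. Decrease $\hbar$ so that, modulo weight $3\hbar$, the brane $M_T$ over $W$ is the direct sum of its arcs.

Let $K_t$ and $K_T$ be the complexes of endomorphism cochains over $W$ that consist of local terms of weight at least zero, taken modulo weight $\hbar$. Use enough cuts that each local term has monotone weight on each chart. These are then finite free differential graded algebras over $\Lambda_0/q^\hbar$. Further cuts do not change their homotopy type, by moving terms. We can compute $K_t$ from either $M'_t$ or $\widetilde M_t$. Conjugation by the $\epsilon$-isomorphism, multiplied by $q^{2\epsilon}$, gives chain maps $K_t\rightleftarrows K_T$. Their composites are homotopic to $q^{4\epsilon}$.

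Write $\bar K$ for the reduction of $K$ modulo positive weights. Our complexes lift modulo $q^{2\hbar}$. Splitting off entries of least valuation shows that $K_t$ is homotopy equivalent to a sum of single generators and of two-term complexes with differential $q^v$, $v>0$. The total number of generators is $\dim H(\bar K_t)$. Call a two-term summand *short* if $v<\hbar/2$, and let $s$ be the number of these.

The complex $K_T$ does not depend on $k$. After decreasing $\hbar$, we may assume that it decomposes into single generators. A chain map from $K_T$ to itself that factors through short summands is then divisible by $q^{\hbar/2}$. Since $q^{4\epsilon}$ factors through $K_t$, we get
$$\dim H(\bar K_T)\le\dim H(\bar K_t)-2s.\tag{6.2}$$

**Step 2: Counting generators.** Use $\widetilde M_t$. The complex $\bar K_t$ has one basis element for each local type on each chart and at each interior cut. The Čech differential sends the element on a chart to those endpoints where its weight is least. A single type therefore contributes one class for each local minimum of its weight on $W$, and one for each interior local maximum. An interval of constancy counts as one point.

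The only other part of the differential comes from the dead pairs. An isolated extremum involving a dead generator occurs equally for its partner, and these classes cancel. The following classes remain:

- two classes at each double point;
- one class at the boundary of $W$ for each pair of ends that lie on the same side and tend to the same point of $Y$, say $b$ in all;
- one class of degree zero for each generator, from its constant diagonal term;
- one class of degree one for each fold, from the dead interval of its differential.

The last two kinds form a cellular cochain complex for the part of $L_t$ over $W$. Hence
$$\dim H(\bar K_t)=2n+b+a+2\ell.\tag{6.3}$$
The projections onto the $a+\ell$ components span a subalgebra $\mathcal D\cong\mathbb C^{a+\ell}$ of $H^0(\bar K_t)$.

For $M_T$, the same analysis gives $b$ classes at the boundary and one for each arc. It also gives, for each ordered pair of distinct arcs through the same point, a direct summand located at $\xi$. The parity of the rank of the whole complex for this pair does not depend on the functions $f_i$. By comparison with a generic smoothing of the two arcs, the summand at $\xi$ has odd Euler characteristic when they interleave. Hence
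$$\dim H(\bar K_T)\ge2\nu+b+a.\tag{6.4}$$

**Step 3: Counting short summands.** Let $Z\subset H^0(\bar K_t)$ be the subalgebra of classes that lift to cocycles modulo $q^{\hbar/2}$. Let $B\subset Z$ be spanned by the targets of short summands. The short summands with source in degree zero number $\operatorname{codim}Z$, and those with target in degree zero number $\dim B$. So
$$s\ge\dim\mathcal D-\dim(\mathcal D\cap Z)+\dim(\mathcal D\cap B).\tag{6.5}$$

The algebra $\mathcal D\cap Z$ is spanned by orthogonal idempotents, each the projection onto a set of components. Let $e$ be one of them. Positive cochains are nilpotent, so $e$ lifts to an idempotent cocycle $\tilde e$ modulo $q^{\hbar/2}$. Let $e'$ be its conjugate by the $\epsilon$-isomorphism, an endomorphism of $M_T$ of weight at least $-2\epsilon$.

Now use $M'_t$, and move the components $h_c$ so that no extra cuts remain outside $U_\xi$. At the points $\xi\pm\delta_0/4$, all off-diagonal terms of the differentials, of the isomorphisms, of $\tilde e$ and of $e'$ have weight at least a fixed $\eta_1>0$. This holds because they are strictly monotone and bounded below by $-2\epsilon$. Up to errors of weight $\eta_1-C\epsilon$, the diagonal entries at these points are therefore multiplicative and unchanged by conjugation and homotopy. For $\tilde e$, and hence for $e'$, they equal $1$ at the ends of the arcs selected by $e$, and $0$ at the other ends.

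The brane $M_T$ is the direct sum of its arcs, so the cocycle $e'$ has equal diagonal entries at the two ends of each arc of $\Gamma$. The arcs selected by $e$ thus make up a union of the $\mu$ loops. At most $\mu$ of our idempotents can therefore select an arc.

Suppose that $e$ selects no arc. Then all of $e'$ has weight at least $\eta_1-C\epsilon$ at $\xi\pm\delta_0/4$. By the argument for $(*)$, a fixed power of $e'$ has weight at least a fixed $\eta_2>0$. Since $\tilde e$ is idempotent, $q^{C\epsilon}\tilde e$ is cohomologous to a cocycle of weight at least $\eta_2$. So $e$ has no component on a generator outside the short summands, which means that $e\in B$.

It follows that $\dim(\mathcal D\cap Z)-\dim(\mathcal D\cap B)\le\mu$. Then (6.5) gives $s\ge a+\ell-\mu$. Together with (6.2), (6.3) and (6.4), this proves (6.1). ∎

## 7. Existence and convergence

*Proof of Theorem 1.1.* Consider flows with surgeries starting at $M_0$, on intervals $[0,T)$, with the following properties. The length does not increase, and the curves form a smooth flow between exceptional times. Each exceptional time is of one of two kinds: either it is a surgery as described in the theorem, or the curves continue smoothly through a degenerate fold.

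Such flows exist for small $T$ by Lemma 2.3, and they agree on overlaps by Theorem 1.2. There are at most $n$ times of the first kind. Between two of these, each time of the second kind lowers the number of folds, by (S). So the flows fit together to one on a maximal interval $[0,T)$, with finitely many exceptional times.

Suppose that $T<\infty$. Proposition 5.2 gives a limit brane $M_T$ on a cornered curve $\Gamma$. Lemmas 4.2 and 2.3 continue it to $[T,T+h)$, and the extended family is $d$-continuous. By Proposition 6.1, either the number of double points drops at $T$, or the curves continue smoothly. In the second case, $T$ is exceptional only if $\Gamma$ has a degenerate fold. The extended flow has the listed properties, which contradicts maximality. ∎

*Proof of Theorem 1.3.* After the last exceptional time the flow is smooth forever, so each component converges smoothly to a closed geodesic [HSS]. These geodesics are shorter than the fibres, so they are not vertical, and $L_t$ has no folds for large $t$. Let $[L^\varphi]\in\mathbb Z^2$ be the total homology class of those with phase $\varphi$. We compare homology classes with pairs (rank, degree), and write $\langle\,,\rangle$ for the Euler form.

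**Step 1: The classes agree.** Let $N$ be a brane with all $P_c=0$ on a non-vertical closed geodesic. The object $E(N)$ is a shift of the direct image of a line bundle under an étale cover. So it is semistable, and its phase is the phase $\theta_N$ of the geodesic. Assume that $\theta_N$ differs modulo $\pi$ from the phases of all limit geodesics and of all $E^\varphi$. Let $N_t$ be the Euler flow of $N$, and take $t$ large.

Follow a type of term in $\operatorname{Hom}(N_t,M_t)$ along the universal cover. Its weight is strictly convex or strictly concave, with one critical point, which is an intersection point of the two curves. Put cuts at these points. If we ignore $D$ and the $P_c$, moving terms retracts $\operatorname{Hom}(N_t,M_t)$ onto one generator for each intersection point, without lowering weights.

Since $D$ and the $P_c$ are positive, the homological perturbation lemma applies. It gives a complex $CF_t$ on these generators, with positive differential, homotopy equivalent to $\operatorname{Hom}(N_t,M_t)$ by maps of weight at least zero. A generator has degree $m$ exactly when $\theta-\theta_N\in(-m\pi,(1-m)\pi)$ at that point. So there is $\eta>0$ such that its weight increases at rate at least $\eta$ if $m\le0$, and decreases at rate at least $\eta$ if $m\ge1$.

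Let $\beta(t)$ be the least number such that every boundary of weight $a$ in $CF^1_t$ has a primitive of weight at least $a-\beta(t)$. An $\epsilon$-isomorphism changes $\beta$ by $O(\epsilon)$, so $\beta$ is continuous. If we keep the cuts fixed, the same matrices compute the complex at time $t+h$, up to errors $O(h^2)$ in the weights. This is because the new critical values differ by $O(h^2)$ from the values at the old critical points.

Suppose that the differential $CF^0_t\to CF^1_t$ is non-zero. Its rank does not depend on $t$, since neither the numbers of generators nor the cohomology do. So for all large $t$,
$$\beta(t)>0,\qquad\beta(t+h)\le\beta(t)-2\eta h+O(h^2).$$
This is impossible, so that differential vanishes. Consequently
$$\sum_{m\le0}(-1)^m\dim\operatorname{Ext}^m(E(N),E)=\sum_{\varphi>\theta_N}\langle[N],[L^\varphi]\rangle.$$

By Serre duality, $\operatorname{Ext}^*(E(N),E^\varphi)$ lies in the single degree $m$ with $\varphi-\theta_N\in(-m\pi,(1-m)\pi)$. So the left side also equals $\sum_{\varphi>\theta_N}\langle[N],[E^\varphi]\rangle$. Choose two independent classes $[N]$ in each gap between consecutive phases, and below the lowest. We conclude that $[L^\varphi]=[E^\varphi]$ for every $\varphi$. In particular the two sets of phases agree.

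**Step 2: The factors agree.** Fix a large $t$, and label each strand by its limiting phase. Every term of $D$ lowers this label. A term of $P_c$ that raises it has strictly convex weight. Move it around the circle indefinitely in the direction of increasing weight. The resulting sum converges, and the iteration in Lemma 5.1 removes all such terms.

The brane is now filtered, with the lower phases as subobjects. Its graded pieces are branes on the components of each limiting phase $\varphi$. They represent shifted vector bundles $A^\varphi$ of class $[L^\varphi]$.

If $\theta_N$ is slightly larger than all values of $\theta$ on these components, the complex of Step 1 shows that $\operatorname{Hom}(E(N),A^\varphi)=0$. So the Harder–Narasimhan phases of $A^\varphi$ are at most $\varphi+o(1)$ as $t\to\infty$. Its rank is fixed, so the slopes of its factors have bounded denominators. Hence $A^\varphi$ is semistable for large $t$.

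Let $\varphi$ be the largest phase. The composite $E^\varphi\to E\to A^\varphi$ is a map in the abelian category of semistable objects of phase $\varphi$. Its kernel maps into the part of $E$ of lower phase, so it maps to zero in $E$. As $E^\varphi$ is a summand of $E$, the kernel is zero. The classes agree, so the composite is an isomorphism. Split off this summand and repeat with the next phase. ∎

Corollary 1.4 is the case of no phases, or of one.

**Remark 7.1.** We list some questions that remain open.

(a) We have treated only Calabi–Yau surfaces of real dimension two. The analogous problem on the sphere, raised in [PW1], and on surfaces of higher genus requires $\mathbb Z/2$-graded or curved versions of the arguments above.

(b) Hahn series were needed only in Step 4 of Proposition 5.2. Does a brane defined over the Novikov field remain defined over it at all non-exceptional times?

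(c) The sign behind Proposition 3.1 is not special to curves. At a transverse intersection of Floer degree zero, the difference of the Lagrangian angles has a fixed sign in every dimension [TY]. Does this determine a canonical flow through singularities in higher dimensions?
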